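\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\B{\mathbb{B}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}

\title[A Liouville Theorem for Developing Maps]{A Liouville Theorem for Developing Maps and the Uniformization of Spherical CR Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the developing map of a closed spherical CR manifold with positive Yamabe constant is injective. In dimension three this was known only for embeddable structures. Here embeddability is a conclusion, and the manifolds are classified. The proof is a mountain pass argument for a M\"obius invariant function of two points. For conformally flat manifolds of bounded curvature, the same argument gives injectivity under a sharp M\"obius invariant inequality which allows negative scalar curvature. We apply this to fully nonlinear Yamabe problems.
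\end{abstract}

\maketitle

\section{Introduction}

For a function $u$ on a planar domain, consider the M\"obius invariant operator
\[
A^u=e^{-u}\Big(-\nabla^2u+\frac12du\otimes du-\frac14|\nabla u|^2I\Big)
\]
and the cones $\Gamma_p=\{\lambda\in\R^2:\lambda_2>(p-2)\lambda_1,\ \lambda_1>(p-2)\lambda_2\}$, $1\le p\le2$. Li, Lu and Lu \cite{LLL} showed that, for $p>1$, every entire solution of an elliptic equation $f(\lambda(A^u))=1$ with $\lambda(A^u)\in\Gamma_p$ comes from a round sphere. On the half-plane $\Gamma_1$ this is false. The simplest counterexample is the pull-back of a round metric by $e^z$, a map which is locally injective but not injective. In dimensions $n\geq3$ the corresponding theorem is due to Li and Li \cite{LL2}, and the optimal cones were found by Chu, Li and Li \cite{CLL}.

To work on a manifold one needs a second Liouville theorem, which excludes maps like $e^z$. A locally conformally flat manifold $(M^n,g)$, $n\ge3$, has a conformal developing map $\Phi:\widetilde M\to\S^n$ on its universal cover. If $g$ is complete and has nonnegative scalar curvature, then $\Phi$ is injective. Schoen and Yau \cite{SY} proved this for $n\ge7$, and under further assumptions in lower dimensions. The remaining cases were settled with minimal hypersurfaces by Lesourd, Unger and Yau \cite{LUY} and Chodosh and Li \cite{ChL}. The existence and compactness theorems of \cite{LL2,CLL} on conformally flat manifolds rest on this injectivity.

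The same question arises for the M\"obius group of the complex ball. A CR manifold $M^{2m+1}$ is \emph{spherical} if it is locally equivalent to $\S^{2m+1}\subset\mathbb C^{m+1}$. It then has a developing map $\Phi:\widetilde M\to\S^{2m+1}$. For closed $M$, the CR Yamabe constant $Y(M)$ is positive exactly when some contact form has positive Webster curvature. Assuming $Y(M)>0$, Cheng, Chiu and Yang \cite{CCY} proved that $\Phi$ is injective for $m\ge3$, and for $m=2$ under an integrability condition on a Green's function. For $m=2$, a positive mass theorem on spin manifolds was proved by Cheng and Chiu \cite{ChC}. See \cite{Cheng} for a recent survey.

Dimension three is different, because the CR positive mass theorem is false there: the Rossi spheres have $Y>0$ and negative mass \cite{CMY2}. It holds when the CR Paneitz operator is nonnegative \cite{CMY1}, and under that hypothesis Chanillo and Yang \cite{CY} proved that $\Phi$ is injective. When $Y>0$, the hypothesis is equivalent to the embeddability of $M$ in some $\mathbb C^N$ \cite{ChCY,Ta}.

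Our main result removes all of these additional assumptions. Manifolds are smooth and connected throughout.

\begin{theo}\label{CR}
Let $M$ be a closed spherical CR manifold of dimension $2m+1\ge3$ with $Y(M)>0$. Then its developing map is injective.
\end{theo}

In dimension three the conclusion fails if $Y(M)=0$; see Example \ref{exCR}. Theorem \ref{CR} leads to a complete description of the positive case. Hausdorff dimension on the CR sphere refers to the distance $|1-\<\xi,\eta\>|^{1/2}$.

\begin{theo}\label{unif}
Let $M$ be a closed spherical CR three-manifold. Then $Y(M)>0$ if and only if $M$ is CR equivalent to $\Omega/G$, where $G\subset PU(2,1)$ is a convex cocompact group acting freely on its domain of discontinuity $\Omega\subset\S^3$, and the limit set of $G$ has Hausdorff dimension less than $1$. In this case:
\begin{enumerate}
\item[(a)] $M$ is embeddable.
\item[(b)] $M$ is diffeomorphic to a connected sum of spherical space forms and copies of $\S^1\times\S^2$.
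\item[(c)] $Y(M)<Y(\S^3)$ unless $M$ is the standard sphere, and $Y(M)$ is attained.
\end{enumerate}
\end{theo}

\begin{rema}
We prove the equivalence, with $1$ replaced by $m$, and statement (c) in every dimension $2m+1$. The ``if'' part was known; see Wang \cite{Wang}. The conformal counterpart of Theorem \ref{unif} goes back to \cite{SY,Iz}. By (a) and \cite{Ta}, the Paneitz hypothesis of \cite{CMY1,CY} holds automatically on spherical three-manifolds with $Y>0$.
\end{rema}

Theorem \ref{CR} is the borderline case of a statement about M\"obius invariant inequalities. Let $\Phi:M^n\to\S^n$, $n\ge2$, be a conformal immersion, and write $g=e^{2w}g_0$, where $g_0$ is the pull-back of the round metric. Set
\begin{equation}\label{schouten}
A_g=\frac12g_0-\nabla^2_{g_0}w+dw\otimes dw-\frac12|dw|_{g_0}^2g_0 .
\end{equation}
For $n\ge3$ this is the Schouten tensor. For $n=2$ and $g=e^u|dx|^2$ in stereographic coordinates, it is $\frac12e^uA^u$. Denote its eigenvalues with respect to $g$ by $\lambda_1\ge\dots\ge\lambda_n$, and put
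\[
\nu(\lambda)=\big(\lambda_2^-\lambda_3^-\cdots\lambda_n^-\big)^{\frac1{n-1}},\qquad t^-=\max\{-t,0\}.
\]

\begin{theo}\label{conf}
Let $(M^n,g)$, $n\ge2$, be complete, and let $\Phi:M\to\S^n$ be a conformal immersion. Assume that $A_g$ is bounded and that, for some constant $\mu>1$,
\begin{equation}\label{H}
\lambda_1\ge\mu\,\nu(\lambda)\quad\text{on }M.
\end{equation}
Then $\Phi$ is injective. In particular, a closed locally conformally flat manifold of dimension $n\ge3$ with $\lambda_1>\nu(\lambda)$ has an injective developing map.
\end{theo}

For $n=2$, condition \eqref{H} says that $\lambda\in\overline\Gamma_p$ with $p=2-1/\mu>1$, so it singles out the cones of \cite{LLL}. For $n\ge3$, nonnegative scalar curvature implies \eqref{H} with $\mu=n-1$. On the other hand, \eqref{H} imposes no restriction at points where $\lambda_2\ge0$.

The theorem is false for $\mu=1$ (Example \ref{exprod}). It is also false if $\nu(\lambda)$ is replaced by $\lambda_2^-$ (Example \ref{extube}). Hence the condition $(1,-1,\dots,-1)\notin\overline\Gamma$, which is optimal for entire solutions \cite{CLL}, is not sufficient for developing maps. Because it assumes bounded curvature, Theorem \ref{conf} does not contain the noncompact case of \cite{LUY,ChL} in full.

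\begin{ques}
Can the boundedness of $A_g$ be dropped in Theorem \ref{conf}?
\end{ques}

Chu, Li and Li \cite[Question 1.1]{CLL} asked when
\begin{equation}\label{yam}
f\big(\lambda(A_{g_v})\big)=1,\qquad g_v=e^{2v}g,
\end{equation}
is solvable for cones which allow negative scalar curvature. On conformally flat manifolds they solved it for convex uniformly elliptic $f$, provided the conformal class contains a metric of positive scalar curvature. We remove this proviso for cones satisfying \eqref{H}. Assume that
\begin{equation}\label{f}
\begin{cases}
f:\R^n\to\R\text{ is symmetric, convex and homogeneous of degree one},\\
\delta\le\partial_{\lambda_i}f\le\delta^{-1}\text{ a.e., for some }\delta>0\text{ and all }i,\\
f(\lambda)\ge0\text{ implies }\lambda_1\geq\mu\,\nu(\lambda),\text{ for some }\mu>1.
\end{cases}
\end{equation}

\begin{theo}\label{exist}
Let $f$ satisfy \eqref{f}, and let $(M^n,g)$, $n\ge3$, be closed and locally conformally flat with $f(\lambda(A_g))>0$. Then \eqref{yam} has a solution in $C^{2,\alpha}(M)$ for some $\alpha\in(0,1)$. Unless $M$ is conformal to the standard sphere, the set of $C^2$ solutions is bounded in $C^{2,\alpha}(M)$.
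\end{theo}

An example is $f=\lambda_1+\tau(\lambda_2+\dots+\lambda_n)$ with $\frac1{n-1}<\tau\le1$. If $n\ge5$ and $\tau<\frac1{n-3}$, then closed quotients of $\S^2\times\mathbb H^{n-2}$ and their small conformally flat deformations satisfy the hypothesis. They have negative Yamabe constant.

The proofs of Theorems \ref{CR} and \ref{conf} use the M\"obius invariant function
\[
Z(x,y)=|1-\<\Phi(x),\Phi(y)\>|\,e^{w(x)+w(y)}.
\]
If $\Phi$ is not injective, the zero set of $Z$ has a component other than the diagonal. A mountain pass between the two gives almost critical points of Morse index at most one. The curvature hypothesis, however, forces two negative directions. On a CR three-manifold the relevant blocks of the Hessian are $2\times2$, and positive Webster curvature places their eigenvalues in the borderline cone $\Gamma_1$ of \cite{LLL}. No positive mass theorem is used.

Functions like $Z$ occur in univalence criteria of Nehari type, where they are estimated along geodesics; see Osgood and Stowe \cite{OS}. Maximum principles for functions of two points were used by Andrews \cite{An} and Brendle \cite{Br}. The new step here is to study a saddle point of $Z$ instead of an extremum.

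Section \ref{twopoint} computes the Hessian of $\log Z$, and Section \ref{pass} contains the mountain pass lemma. Theorems \ref{CR} and \ref{conf} are proved in Section \ref{liouville}, Theorem \ref{unif} in Section \ref{uniformization}, and Theorem \ref{exist} in Section \ref{yamabe}. Appendix \ref{app} holds two elementary lemmas on reflections.

\section{The two-point function}\label{twopoint}

We treat the two geometries together. In the conformal case, let $S=\S^n\subset\R^{n+1}$ and $H=TS$. In the CR case, let $S=\S^{2m+1}\subset\mathbb C^{m+1}$, let $H$ be the maximal complex subbundle of $TS$, and put $n=2m$. Thus $H$ has real rank $n\geq2$ in both cases. We write $\<\cdot,\cdot\>$ for the Euclidean or Hermitian product, and $g_0$ for the Euclidean metric restricted to $H$.

A M\"obius transformation is a conformal or CR automorphism $\gamma$ of $S$. These maps extend to the open unit ball $\B$ and act transitively on pairs of distinct points of $S$. Defining $|\gamma'|$ by $\gamma^*g_0=|\gamma'|^2g_0$, we have
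\begin{equation}\label{cross}
|1-\<\gamma\xi,\gamma\eta\>|=|\gamma'(\xi)|\,|\gamma'(\eta)|\,|1-\<\xi,\eta\>|.
\end{equation}
If $p=\gamma^{-1}(0)\in\B$, then in the two cases respectively
\begin{equation}\label{poisson}
|\gamma'(\xi)|=\frac{1-|p|^2}{|\xi-p|^2},\qquad |\gamma'(\xi)|=\frac{(1-|p|^2)^{1/2}}{|1-\<\xi,p\>|}.
\end{equation}

Let $\Phi:X\to S$ be a conformal or CR local diffeomorphism. In the conformal case $X$ carries a metric $g=e^{2w}\Phi^*g_0$, and
\begin{equation}\label{law}
A_{e^{2v}g}=A_g-\nabla^2v+dv\otimes dv-\tfrac12|dv|^2g.
\end{equation}
In the CR case, let $\theta_0$ be the contact form on $S$ with Levi metric $g_0$. Then $X$ carries a contact form $\theta=e^{2w}\Phi^*\theta_0$. We let $g$ be its Webster metric, so that $g=e^{2w}\Phi^*g_0$ on $H$. The sub-Laplacian is $\Delta_b=\tr_H\nabla_g^2$. Let $R_\theta$ be the Webster curvature. For a dimensional constant $a>0$, the operator $D_\theta=-a\Delta_b+R_\theta$ satisfies
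\begin{equation}\label{lawCR}
D_\theta u=R_{\hat\theta}\,u^{1+2/m},\qquad\hat\theta=u^{2/m}\theta;
\end{equation}
see \cite{JL1}.

On $X\times X$, with the product metric, define
\[
Z(x,y)=|1-\<\Phi(x),\Phi(y)\>|\,e^{w(x)+w(y)},\qquad \ell=\log Z\ \text{ on }\{Z>0\}.
\]
The function $Z^2$ is smooth, and it vanishes exactly where $\Phi(x)=\Phi(y)$. By \eqref{cross}, $Z$ does not change if $\Phi$ is replaced by $\gamma\circ\Phi$ while $g$ is kept fixed. If $X$ is the universal cover of $M$ and $g$ is lifted from $M$, then $Z$ is therefore invariant under the diagonal action of $\pi_1(M)$.

\begin{lemm}\label{hess}
Let $Z(x,y)>0$. In orthonormal bases, the restriction of $\nabla^2\ell$ to $H_x\oplus H_y$ has the form
\[
\begin{pmatrix}-P(x,y)&Z^{-1}O\\ Z^{-1}O^T&-P(y,x)\end{pmatrix},\qquad O\in O(n).
\]
In the conformal case,
\begin{equation}\label{Pconf}
P(x,y)=A_g(x)+d_x\ell\otimes d_x\ell-\tfrac12|d_x\ell|^2g.
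\end{equation}
In the CR case,
\begin{equation}\label{PCR}
\tr P(x,y)=\frac{R_\theta(x)}{am}-m\,\big|d_x\ell|_H\big|^2.
\end{equation}
\end{lemm}

\begin{proof}
Fix $y$. In the conformal case, $Z(\cdot,y)^{-2}g$ is a constant multiple of the Euclidean metric in stereographic projection from $\Phi(y)$. Its tensor \eqref{schouten} vanishes, and \eqref{law} with $v=-\ell$ gives \eqref{Pconf}.

In the CR case, $Z(\cdot,y)^{-2}\theta$ is a constant multiple of the Heisenberg contact form under the Cayley transform with pole $\Phi(y)$. Its Webster curvature vanishes, so $D_\theta e^{-m\ell}=0$ by \eqref{lawCR}. This is \eqref{PCR}.

For the mixed block we may assume $\xi:=\Phi(x)=-\Phi(y)$, so that $Z=2e^{w(x)+w(y)}$. For $e\in H_x$ and $e'\in H_y$, the vectors $V=d\Phi(e)$ and $V'=d\Phi(e')$ lie in $\xi^\perp$. The terms $w(x)$ and $w(y)$ do not contribute to mixed derivatives. Differentiating $\operatorname{Re}\log(1-\<\cdot,\cdot\>)$ at $(\xi,-\xi)$, we obtain
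\[
\nabla^2\ell\big((e,0),(0,e')\big)=-\tfrac12\operatorname{Re}\<V,V'\>
=-\frac1Z\operatorname{Re}\<e^{w(x)}V,e^{w(y)}V'\>.
\]
The maps $e\mapsto e^{w(x)}V$ and $e'\mapsto e^{w(y)}V'$ are isometries onto $\xi^\perp$. Hence the mixed block is $Z^{-1}$ times an orthogonal matrix.
\end{proof}

\begin{lemm}\label{index}
Let $A,B$ be symmetric $n\times n$ matrices whose eigenvalues satisfy \eqref{H} for some $\mu>1$. Let $O\in O(n)$ and $c>0$. Then
\[
\mathcal H=\begin{pmatrix}-A&cO\\ cO^T&-B\end{pmatrix}
\]
has at least two negative eigenvalues. This holds in particular if $\tr A>0$ and $\tr B>0$.
\end{lemm}

\begin{proof}
After conjugating $B$ we may assume $O=I$. If $\lambda_2(A)\ge0$, then $A\ge0$ on some plane $E$. For small $s>0$, the form $\mathcal H$ is negative definite on the plane $\{(e,-se):e\in E\}$, and we are done. The same applies to $B$.

Suppose then that $\lambda_2(A),\lambda_2(B)<0$. By \eqref{H}, $\lambda_1(A),\lambda_1(B)>0$. Completing the square gives
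\[
\mathcal H(e,e')=-A(e-cA^{-1}e')\cdot(e-cA^{-1}e')+(c^2A^{-1}-B)e'\cdot e'.
\]
The first term has one negative direction. If $\mathcal H$ had no other, then $B\le c^2A^{-1}$. In decreasing order, the eigenvalues of $A^{-1}$ are
\[
\lambda_1(A)^{-1}>0>\lambda_n(A)^{-1}\ge\dots\ge\lambda_2(A)^{-1}.
\]
Comparing ordered eigenvalues, we would get
\[
\lambda_1(A)\lambda_1(B)\le c^2\le\lambda_{n+2-j}(A)\lambda_j(B),\qquad 2\le j\le n.
\]
Taking the geometric mean over $j$ gives $\lambda_1(A)\lambda_1(B)\le\nu(\lambda(A))\,\nu(\lambda(B))$. This contradicts \eqref{H}.

Finally, if $\tr A>0$ and $\lambda_2(A)<0$, then $\lambda_1>\sum_{j\ge2}|\lambda_j|\ge\nu(\lambda)$. So a matrix of positive trace satisfies \eqref{H} for some $\mu>1$.
\end{proof}

\section{A mountain pass lemma}\label{pass}

The function $Z$ need not satisfy the Palais--Smale condition, so we look for almost critical points with control of the Hessian. Results of this kind in Hilbert spaces are due to Fang and Ghoussoub \cite{FG}. We give a direct proof of the version we need, using Struwe's monotonicity trick \cite{St}.

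\begin{prop}\label{mp}
Let $(N,h)$ be a complete manifold with bounded sectional curvature. Let $\Psi\ge0$ be smooth on $N$, and let $p,q\in N$. Suppose that
\[
c:=\inf_\beta\max_\beta\Psi>\max\{\Psi(p),\Psi(q)\},
\]
where $\beta$ ranges over the paths from $p$ to $q$. Then there are $z_i\in N$ and $\eta_i\to0$ such that $\Psi(z_i)\to c$, $|\nabla\Psi(z_i)|\to0$, and $\nabla^2\Psi(z_i)+\eta_ih$ has at most one negative eigenvalue.
\end{prop}

\begin{proof}
\emph{Step 1: the penalization.} Since the curvature is bounded, there is a smooth proper function $F_0\ge1$ with bounded gradient and Hessian; see \cite{Tam}.

Take an embedding $\iota_0$ of $N$ into a Euclidean space, and a locally finite partition of unity $\{\chi_j\}$ with compact supports. For sufficiently small $\delta_j>0$, the map
\[
\iota=\Big(\sum_j\delta_j\chi_j\Big)(1,\iota_0):N\to\R^k
\]
is bounded in $C^2$. It is an immersion because $\sum\delta_j\chi_j>0$. By Sard's theorem, for each $\epsilon>0$ the function $\Psi+\epsilon(F_0+b\cdot\iota)$ is Morse for almost every $b\in\R^k$.

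By Fubini's theorem we can fix a small $b$ with the following properties. The function $F=F_0+b\cdot\iota$ is nonnegative and proper, $|\nabla F|+|\nabla^2F|\le C$, and $\Psi_\epsilon=\Psi+\epsilon F$ is Morse for almost every $\epsilon\in(0,1)$.

\emph{Step 2: the choice of $\epsilon$.} Let $c(\epsilon)=\inf_\beta\max_\beta\Psi_\epsilon$. This function is nondecreasing and tends to $c$ as $\epsilon\to0$. Its derivative is therefore integrable near $0$. Hence there are $\epsilon_i\to0$ such that $\Psi_{\epsilon_i}$ is Morse, $c'(\epsilon_i)$ exists, and $\epsilon_ic'(\epsilon_i)\to0$. We may assume that $c(\epsilon_i)>\max\{\Psi_{\epsilon_i}(p),\Psi_{\epsilon_i}(q)\}$.

\emph{Step 3: the critical point.} Fix $\epsilon=\epsilon_i$ and put $t=c(\epsilon)$. The Morse function $\Psi_\epsilon$ is proper. For small $\eta>0$, the set $\{\Psi_\epsilon\le t+\eta\}$ retracts onto the union of $\{\Psi_\epsilon\le t-\eta\}$ and the descending cells of the critical points at level $t$; see \cite[\S3]{Mi}.

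The points $p$ and $q$ lie in $\{\Psi_\epsilon\le t-\eta\}$. They are joined in $\{\Psi_\epsilon\le t+\eta\}$ but not in $\{\Psi_\epsilon\le t-\eta\}$. Only cells of dimension one can join different components. So there is a path $\beta$ from $p$ to $q$ on which $\Psi_\epsilon\le t$, with equality exactly on a nonempty finite set of critical points of index one. Let $z_i$ minimize $F$ on this finite set. As $s\to0^+$,
\[
c(\epsilon-s)\le\max_\beta(\Psi_\epsilon-sF)\le t-sF(z_i)+o(s).
\]
Thus $F(z_i)\le c'(\epsilon_i)$, and $\Psi(z_i)=c(\epsilon_i)-\epsilon_iF(z_i)\to c$. At $z_i$ we also have $|\nabla\Psi|\le C\epsilon_i$ and $\nabla^2\Psi+C\epsilon_ih\ge\nabla^2\Psi_{\epsilon_i}$. The last form has exactly one negative eigenvalue.
\end{proof}

\section{Liouville Theorems}\label{liouville}

In the setting of Theorem \ref{conf}, let $X=M$. In the setting of Theorem \ref{CR}, choose a contact form on $M$ with positive Webster curvature and lift it to $X=\widetilde M$. Then $\inf_XR_\theta>0$. In both cases $(X,g)$ is complete with bounded curvature. Let $d$ be its Riemannian distance.

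\begin{lemm}\label{gap}
There are $r_0,\delta_0>0$ such that $Z(x,y)>0$ if $0<d(x,y)\le r_0$, and $Z(x,y)\ge\delta_0$ if $d(x,y)=r_0$.
\end{lemm}

\begin{proof}
In the CR case this follows from the local injectivity of $\Phi$, the invariance of $Z$ under $\pi_1(M)$, and the compactness of $M$.

In the conformal case we argue as in \cite{OS}. Choose $k>0$ with $A_g\le2k^2g$. Let $\beta$ be a unit speed geodesic starting at $y$, and put $\varphi(s)=\sqrt{2Z(\beta(s),y)}$. Then $\varphi(0)=0$ and $\varphi'(0^+)=1$. Formula \eqref{Pconf} can be written as
\[
\nabla^2_xZ=-ZA_g+\frac{|d_xZ|^2}{2Z}\,g.
\]
It gives $\varphi''+k^2\varphi\ge0$ as long as $\varphi>0$. By Sturm comparison, $\varphi(s)\ge k^{-1}\sin ks$ for $0\le s\le\pi/k$. Take $r_0=\pi/(2k)$ and $\delta_0=1/(2k^2)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{CR} and \ref{conf}]
Suppose that $\Phi(x_*)=\Phi(y_*)$ with $x_*\ne y_*$. On $N=X\times X$, with the product metric $h$, the function $\Psi=Z^2$ vanishes at $p=(x_*,x_*)$ and at $q=(x_*,y_*)$. By Lemma \ref{gap}, $d(x_*,y_*)>r_0$. Every path from $p$ to $q$ therefore meets $\{d=r_0\}$, and the mountain pass level satisfies $c\ge\delta_0^2$.

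Let $z_i=(x_i,y_i)$ be given by Proposition \ref{mp}. Then $Z(z_i)\to\sqrt c>0$ and $|\nabla\ell(z_i)|\to0$. Since
\[
\nabla^2\ell=\frac{\nabla^2\Psi}{2\Psi}-2\,d\ell\otimes d\ell,
\]
there are $\eta_i'\to0$ such that $\nabla^2\ell(z_i)+\eta_i'h$ has at most one negative eigenvalue. The same holds for its restriction to $H_{x_i}\oplus H_{y_i}$. By Lemma \ref{hess}, this restriction is
\[
\mathcal H_i=\begin{pmatrix}-A_i&c_iO_i\\ c_iO_i^T&-B_i\end{pmatrix},
\]
where $A_i=P(x_i,y_i)-\eta_i'I$, $B_i=P(y_i,x_i)-\eta_i'I$ and $c_i=Z(z_i)^{-1}$.

In the CR case, \eqref{PCR} and $\inf R_\theta>0$ show that $\tr A_i>0$ and $\tr B_i>0$ for large $i$. This contradicts Lemma \ref{index} and proves Theorem \ref{CR}.

In the conformal case, \eqref{Pconf} gives $A_i=A_g(x_i)+o(1)$ and $B_i=A_g(y_i)+o(1)$. Since $A_g$ is bounded, a subsequence of $\mathcal H_i$ converges. The limit has at most one negative eigenvalue, the limit of $c_i$ is positive, and the limits of $A_i$ and $B_i$ satisfy \eqref{H}. This again contradicts Lemma \ref{index}.

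For the last assertion of Theorem \ref{conf}, compactness turns $\lambda_1>\nu(\lambda)$ into \eqref{H}, and we apply the first assertion to the universal cover.
\end{proof}

The following examples show that the hypotheses are sharp.

\begin{exam}\label{exCR}
Let $C=\S^3\cap\R^2\subset\mathbb C^2$ and $\Omega=\S^3\setminus C$. The function
\[
u(\xi)=\int_C|1-\<\xi,\eta\>|^{-1}ds(\eta)
\]
satisfies $D_{\theta_0}u=0$ on $\Omega$. The circle $C$ is tangent to $H$, so \eqref{cross} shows that $u^2\theta_0$ is invariant under $SO_0(2,1)$. If $G$ is a torsion-free cocompact lattice in this group, then $\Omega/G$ is a closed spherical CR three-manifold with a contact form of zero Webster curvature. Its developing map is the universal covering of $\Omega$. It is not injective, because $\pi_1(\Omega)=\mathbb Z$.
\end{exam}

\begin{exam}\label{exprod}
Let $r$ be the distance to $\R^{n-2}\subset\R^n$. The universal cover of $(\R^n\setminus\R^{n-2},r^{-2}|dx|^2)$ is $\mathbb H^{n-1}\times\R$, and its developing map is not injective. Here $\lambda=\frac12(1,-1,\dots,-1)$, so \eqref{H} holds with $\mu=1$. For $n=2$ the developing map is $e^z$.
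\end{exam}

\begin{exam}\label{extube}
Let $\Sigma$ be a closed minimal surface in a quasi-Fuchsian three-manifold, with principal curvatures $\pm b$, where $0\le b<1$ and $b\not\equiv0$; see \cite{Uh}. Lift it to $\mathbb H^3\subset\mathbb H^4\subset\R^{4,1}$. Its unit normals $\mathbf n$ in $\mathbb H^4$ are parametrized by an angle $t$.

For $x$ on the lifted surface, the vectors $X_\pm=x\pm\mathbf n$ are null. The metric $g=\<dX_+,dX_+\>$ on $\Sigma\times\S^1$ is conformally flat, and $A_g=-\frac12\<dX_+,dX_-\>$. Hence
\[
\lambda=\tfrac12\big(1,-s,-s^{-1}\big),\qquad s=\frac{1-|b\cos t|}{1+|b\cos t|},
\]
and $\lambda_1$ belongs to the unit vector $\partial_t$. The developing map $[X_+]$ is periodic in $t$, so it is not injective. Note that $\lambda_1=\nu(\lambda)$ everywhere.

Let $E=\partial_t^\perp$, and let $\mathcal L\psi=\nabla^2\psi(\partial_t,\partial_t)+\frac12\tr_E\nabla^2\psi$. This operator is elliptic. The closed set $\{s=1\}$ is not the whole manifold, so solving a Dirichlet problem gives a smooth $\psi$ with $\mathcal L\psi=-1$ near it. Take the eigenvalues of $A_{e^{2\epsilon\psi}g}$ with respect to $g$. They satisfy
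\[
\lambda_1+\lambda_2\ge\frac{1-s}2-C\epsilon,\qquad
\lambda_1+\lambda_2\ge-\frac{(1-s)^2}{4s}-\epsilon\mathcal L\psi-C\epsilon^2 .
\]
The second bound follows by averaging the trace over the planes containing $\partial_t$. For small $\epsilon$, the first bound is positive where $1-s>2C\epsilon$, and the second is positive elsewhere. By compactness, $e^{2\epsilon\psi}g$ satisfies $\lambda_1\ge\mu\lambda_2^-$ for some $\mu>1$.
\end{exam}

\section{Uniformization}\label{uniformization}

Let $M$ be closed, in either geometry, and let $\Phi$ be injective. We identify $\widetilde M$ with $\Omega=\Phi(\widetilde M)$, and $\pi_1(M)$ with a discrete group $G$ of M\"obius transformations. Put $\Lambda=S\setminus\Omega$, and fix a compact set $K\subset\Omega$ whose $G$-translates cover $\Omega$.

\begin{lemm}\label{proper}
The orbit $G(0)\subset\B$ accumulates only in $\Lambda$, and $w(\xi)\to\infty$ as $\xi\in\Omega$ approaches $\Lambda$.
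\end{lemm}

\begin{proof}
Let $\gamma_i\in G$ be distinct, with $\gamma_i^{-1}(0)\to\xi_0\in S$. By \eqref{poisson}, $|\gamma_i'|\to0$ locally uniformly on $S\setminus\{\xi_0\}$. Hence $\vol(\gamma_iV)\to\vol(S)$ for every neighborhood $V$ of $\xi_0$. A point of $\Omega$ has a neighborhood with pairwise disjoint translates, so $\xi_0\in\Lambda$. In particular, $|\gamma_i'|\to0$ uniformly on $K$. The second assertion now follows from $w\circ\gamma=w-\log|\gamma'|$.
\end{proof}

We use the following standard facts about a discrete group $G\subset PU(m+1,1)$. It acts properly discontinuously on $\B\cup\Omega(G)$, where $\Omega(G)$ is the complement in $S$ of the limit set. It is called \emph{convex cocompact} if $(\B\cup\Omega(G))/G$ is compact; finite groups are included. In that case $G$ is word hyperbolic, and its boundary is the limit set. If $G$ is moreover infinite, then the series
\[
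\mathcal P(s)=\sum_{\gamma\in G}\big(1-|\gamma(0)|^2\big)^{s/2}
\]
converges exactly when $s$ exceeds the Hausdorff dimension of the limit set; see \cite{Cor,Coo}.

\begin{proof}[Proof of Theorem \ref{unif}]
Except in Step 4 we work in dimension $2m+1$. Assume $Y(M)>0$, and choose $\theta$ with $R_\theta>0$. By Theorem \ref{CR}, $M=\Omega/G$ as above. Let $R_0$ be the Webster curvature of $\theta_0$. For $p\in\B$, choose a M\"obius transformation $\gamma_p$ with $\gamma_p(p)=0$, and set
\[
U_p=\big(e^{-w}|\gamma_p'|\big)^m .
\]
Then $U_p^{2/m}\theta=\gamma_p^*\theta_0$. Hence $U_{\gamma p}\circ\gamma=U_p$ for $\gamma\in G$, and
\begin{equation}\label{Ueq}
-a\Delta_bU_p+R_\theta U_p=R_0U_p^{1+2/m}\quad\text{on }\Omega.
\end{equation}
By Lemma \ref{proper}, $U_p$ tends to $0$ at $\Lambda$. We write $U=U_0$. All integrals below use the volume form of $\theta$.

\emph{Step 1: $G$ is convex cocompact.} At a maximum point of $U_p$, equation \eqref{Ueq} gives $U_p^{2/m}\ge\min R_\theta/R_0$. Translate this point into $K$ and use \eqref{poisson}. We find $\kappa>0$ such that every $G$-orbit in $\B$ meets
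\[
\mathcal B=\big\{p\in\overline\B:\ (1-|p|^2)^{1/2}\ge\kappa\,|1-\<\xi,p\>|\text{ for some }\xi\in K\big\}.
\]
The set $\mathcal B$ is compact, and $\mathcal B\cap S=K$. By Lemma \ref{proper}, $\Omega\subset\Omega(G)$. A point of $\Omega(G)$ has a neighborhood which meets only finitely many translates of $\mathcal B$. Being a limit of points of $\B$, it lies in one of them. Thus $\Omega(G)=\Omega$, the translates of $\mathcal B$ cover $\B\cup\Omega$, and $G$ is convex cocompact.

\emph{Step 2: the dimension of $\Lambda$.} Test \eqref{Ueq} with the compactly supported function $\psi_t=\min\{1,(U-t)_+/t\}$, $t>0$. The gradient term is nonnegative, so
\[
\int_\Omega\big(R_\theta-R_0U^{2/m}\big)U\psi_t\le0 .
\]
Outside a compact set, the bracket is at least $\frac12\min R_\theta$. Letting $t\to0$, we get $U\in L^1(\Omega)$. By \eqref{poisson},
\[
U\circ\gamma=|\gamma'|^mU\ge2^{-m}\big(1-|\gamma(0)|^2\big)^{m/2}U .
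\]
Integrating over a fundamental domain and summing over $G$ gives $\mathcal P(m)<\infty$. Therefore $\dim\Lambda<m$.

\emph{Step 3: the converse.} Let $M=\Omega(G)/G$ with $G$ convex cocompact and limit set of dimension less than $m$. Then $\mathcal P(m)<\infty$. By \eqref{poisson}, $u=\sum_{\gamma\in G}|\gamma'|^m$ converges in $C^\infty_{loc}(\Omega(G))$. The form $u^{2/m}\theta_0$ is $G$-invariant, and $D_{\theta_0}u=R_0\sum|\gamma'|^{m+2}>0$. So $Y(M)>0$.

\emph{Step 4: proof of} (a) \emph{and} (b). Let $m=1$. Since $\dim\Lambda<1$, the set $\Lambda$ is totally disconnected.

A nontrivial element of $G$ cannot fix a complex line meeting $\B$ pointwise. Indeed, the boundary circle of that line could neither meet $\Omega$ nor lie in $\Lambda$. Hence $(\B\cup\Omega)/G$ is a compact complex surface with finitely many interior quotient singularities and with strictly pseudoconvex boundary $M$. After resolving the singularities, $M$ is the strictly pseudoconvex boundary of a compact complex manifold. Such a boundary is embeddable \cite{BdM,Ko}. This proves (a).

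A word hyperbolic group with totally disconnected boundary is virtually free; see \cite{KB}. So $\pi_1(M)$ has no torsion-free subgroup of cohomological dimension three, and $M$ has no aspherical prime summand. As $M$ is orientable, each prime summand is $\S^1\times\S^2$ or has finite fundamental group. The latter are spherical space forms by Perelman's theorem; see \cite{MT}. This proves (b).

\emph{Step 5: proof of} (c). Put $r=2+2/m$ and $E(u)=\int(a|\nabla_bu|^2+R_\theta u^2)$. Then $Y(M)=\inf E(u)/\|u\|_r^2$. If $G$ is trivial, then $\Omega$ is compact and $M=S$.

Otherwise we use Aubin's argument for coverings, which was extended to infinite coverings in \cite{AN}. For small $t>0$, let
\[
V_\gamma=(U-t)_+\circ\gamma,\qquad u_t=\Big(\sum_{\gamma\in G}V_\gamma^r\Big)^{1/r}.
\]
The sum is locally finite, so $u_t$ is a Lipschitz function on $M$. Since $r>2$, we have $|\nabla_bu_t|^2\le\sum|\nabla_bV_\gamma|^2$ and $u_t^2\le\sum V_\gamma^2$. The defect
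\[
\mathcal D_t=\int_MR_\theta\Big(\sum_\gamma V_\gamma^2-u_t^2\Big)
\]
is positive for small $t$, because $G$ is nontrivial. It increases as $t$ decreases, because $\sum s_j^2-(\sum s_j^r)^{2/r}$ is nondecreasing in each $s_j\ge0$.

Let $\mathcal V=\int_\Omega U^r=\vol_{\theta_0}(\Omega)$. Testing \eqref{Ueq} with $(U-t)_+$ gives
\[
E(u_t)\le R_0\int_\Omega U^{r-1}(U-t)_+-\mathcal D_t\le R_0\mathcal V-\mathcal D_t .
\]
Also $\int_Mu_t^r\to\mathcal V$ as $t\to0$. Consequently,
\[
Y(M)<R_0\mathcal V^{1-2/r}\le R_0\vol_{\theta_0}(S)^{1-2/r}=Y(S).
\]
The last equality, and the fact that $Y(S)$ is attained, are proved in \cite{JL2}. By \cite{JL1}, the infimum $Y(M)$ is attained whenever $Y(M)<Y(S)$.
\end{proof}

\section{Fully nonlinear Yamabe problems}\label{yamabe}

In this section we prove Theorem \ref{exist}. By \eqref{f} and Theorem \ref{conf}, $M=\Omega/G$, and we keep the notation of Section \ref{uniformization}.

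Suppose first that $\Lambda$ is empty. Then $M$ is a spherical space form, and a suitably scaled round metric solves \eqref{yam}. By \eqref{f}, $f(1,-1,\dots,-1)<0$. Hence \cite[Theorem 1.1]{CLL} shows that every solution lifts to a round metric of fixed curvature. Such a metric corresponds to a fixed point of $G$ in $\B$. If $G$ is nontrivial, this point is unique, since $G$ acts freely on $S$. From now on, let $\Lambda\ne\emptyset$.

For a symmetric tensor $T$, write $F(T)=f(\lambda(g^{-1}T))$. By homogeneity, \eqref{yam} reads $F(A_{g_v})=e^{2v}$. In view of \eqref{law}, the operator $v\mapsto F(A_{g_v})$ is uniformly elliptic, convex in the Hessian, and of quadratic growth in the gradient. Consider an equation
\[
F(A_{g_v})=\psi\,e^{\beta v},
\]
with $\psi$ Lipschitz and $\beta$ constant. For such equations, a bound on $|v|$ implies a $C^{2,\alpha}$ bound, with constants that do not depend on the smoothness of $f$; see \cite{Tr1,Tr2} and \cite[Chapter 8]{CC}. We refer to this as the \emph{interior estimate}.

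For a round ball $B$, let $\sigma_B$ be the inversion in $\partial B$. A continuous conformal metric $\hat g$ on $\Omega$ has the \emph{reflection property} if
\begin{equation}\label{refl}
\sigma_B^*\hat g\le\hat g\ \text{ on }\Omega\setminus B,\quad\text{whenever }\overline B\subset\Omega.
\end{equation}
Let $\mathcal K$ be the set of $\phi\in C^0(M)$ with mean zero such that the lift of $g_\phi$ satisfies \eqref{refl}. This set is closed and convex. It is equi-Lipschitz by Lemma \ref{A1}, hence compact. It is nonempty by Lemma \ref{A2}.

Let $v\in C^2(M)$ and $\overline B\subset\Omega$, and write
\[
\sigma_B^*g_v=e^{2q}g_v\quad\text{on }\Omega\setminus B.
\]
Then $q=0$ on $\partial B$. The metric $\sigma_B^*g_v$ extends to $S\setminus B$, so Lemma \ref{proper} shows that $q\to-\infty$ at $\Lambda$.

\begin{lemm}\label{moving}
If $v\in C^2(M)$ solves \eqref{yam}, then $g_v$ satisfies \eqref{refl}.
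\end{lemm}

\begin{proof}
We move spheres as in \cite{LL2}. Choose Euclidean coordinates with $\infty\in\Lambda$, and write $g_v=\rho^2|dy|^2$. Fix $x\in\Omega$. For $0<r<\dist(x,\partial\Omega)$, let $q_r$ be the function $q$ of the ball $B_r(x)$.

By Lemma \ref{proper}, $\rho(y)\ge c(1+|y|^2)^{-1}$ on $\Omega$. This bound and the $C^1$ regularity of $\rho$ near $x$ give $q_r\le0$ for small $r$, by the computation in \cite[Section 3]{LLL}. Let $\bar r$ be the largest radius up to which $q_r\le0$, and suppose that $\bar r<\dist(x,\partial\Omega)$.

Both $g_v$ and its reflection solve \eqref{yam}. So $q_{\bar r}$ solves a linear, locally uniformly elliptic equation with locally bounded coefficients on the connected set $\Omega\setminus\overline{B_{\bar r}(x)}$. It is not identically zero. By the strong maximum principle and the Hopf lemma, it is negative there, and its radial derivative on $\partial B_{\bar r}(x)$ is negative. Moreover, $q_r\to-\infty$ at $\Lambda$ uniformly for $r$ near $\bar r$. Hence $q_r\le0$ for $r$ slightly larger than $\bar r$, a contradiction.
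\end{proof}

\begin{lemm}\label{aux}
For each $\phi\in\mathcal K$ there is a unique $v\in C^{2,\alpha}(M)$ with
\begin{equation}\label{auxeq}
f\big(\lambda(A_{g_v})\big)=e^{3(\phi-v)}.
\end{equation}
Its $C^{2,\alpha}$ norm is bounded independently of $\phi$, and $g_v$ satisfies \eqref{refl}.
\end{lemm}

\begin{proof}
The equation is $F(A_{g_v})=e^{3\phi-v}$. Uniqueness follows from the maximum principle. For existence, mollify $f$ and $\phi$; this preserves the symmetry, convexity and ellipticity of $f$. Then apply the method of continuity to
\[
F(A_{g_v})=\big((1-t)F(A_g)+te^{3\phi}\big)e^{-v},\qquad0\le t\le1,
\]
starting from $v=0$. The linearization is invertible because the right side is strictly decreasing in $v$. Since $F(A_g)>0$, evaluation at the extrema of $v$ bounds $|v|$. The interior estimate then gives closedness, allows us to remove the mollification, and gives the stated bound.

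Suppose that \eqref{refl} fails for some ball $B$. Then $q$ attains a positive maximum $s$ at an interior point $x$. By \eqref{law}, $A_{\sigma_B^*g_v}\ge A_{g_v}$ at $x$. Hence \eqref{auxeq} gives
\[
e^{3(\phi-v)(\sigma_Bx)}\ge e^{-2s}e^{3(\phi-v)(x)}.
\]
On the other hand, $\sigma_B^*g_\phi\le g_\phi$ and $\sigma_B^*g_v=e^{2s}g_v$ at $x$. Therefore
\[
(\phi-v)(\sigma_Bx)\le(\phi-v)(x)-s .
\]
Together these give $e^{-3s}\ge e^{-2s}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
For $\phi\in\mathcal K$, let $v$ solve \eqref{auxeq}, and let $\mathcal T\phi$ be $v$ minus its mean. By Lemma \ref{aux}, $\mathcal T$ maps $\mathcal K$ into itself. It is continuous by uniqueness and the uniform bound. Schauder's theorem gives a fixed point, and for it the right side of \eqref{auxeq} is a positive constant. A constant multiple of $g_v$ then solves \eqref{yam}.

Now let $v$ be any $C^2$ solution. Lemmas \ref{moving} and \ref{A1} bound its oscillation. At its extrema, the equation $F(A_{g_v})=e^{2v}$ gives
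\[
e^{2\max v}\ge\min F(A_g)>0,\qquad e^{2\min v}\le\max F(A_g).
\]
Thus $|v|\le C$, and the interior estimate completes the proof.
\end{proof}

\appendix
\section{Two Lemmas on Reflections}\label{app}

We use Euclidean coordinates with $\infty\in\Lambda$. The first lemma is a form of a calculus lemma in \cite{LL2}.

\begin{lemm}\label{A1}
If $\rho^2|dx|^2$ satisfies \eqref{refl}, then $\log\rho$ is locally Lipschitz, and $|\nabla\log\rho(x)|\le4/\dist(x,\partial\Omega)$ almost everywhere.
\end{lemm}

\begin{proof}
Let $d=\dist(x,\partial\Omega)$, with any large finite value if $\Omega=\R^n$, and let $0<|y-x|<d/4$. Choose $z$ with $|z-x|=d/4$ such that $x$ lies between $z$ and $y$. The ball with center $z$ and radius $(|x-z||y-z|)^{1/2}$ has closure in $\Omega$, and its inversion maps $y$ to $x$. So \eqref{refl} gives
\[
\rho(x)\le\frac{|y-z|}{|x-z|}\,\rho(y)=\Big(1+\frac{4|x-y|}d\Big)\rho(y).
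\]
Exchanging $x$ and $y$ completes the proof.
\end{proof}

\begin{lemm}\label{A2}
There is a continuous $G$-invariant conformal metric on $\Omega$ which satisfies \eqref{refl}.
\end{lemm}

\begin{proof}
For $b\in\Lambda$, the density $|x-b|^{-2}$, read as $1$ if $b=\infty$, satisfies \eqref{refl}. This is clear for $b=\infty$. Otherwise, taking $B$ to be the unit ball, it follows from
\[
|x|^2\Big|\frac x{|x|^2}-b\Big|^2-|x-b|^2=(|b|^2-1)(|x|^2-1)\ge0 .
\]
If $\Lambda=\{\infty\}$, then $G$ acts freely by similarities, hence by isometries, and we take the Euclidean metric. Otherwise we take Ferrand's density \cite{Fe},
\[
\rho(x)=\sup_{b,b'\in\Lambda,\ b\ne b'}\frac{|b-b'|}{|x-b||x-b'|}.
\]
It is positive, locally Lipschitz and M\"obius covariant, so it defines a $G$-invariant metric. It satisfies \eqref{refl}, because that property is preserved by constant multiples, geometric means and suprema.
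\end{proof}

\end{document}
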